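\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\win}{\mathrm{win}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\KK}{\mathbb{K}}

\title{Polynomial-Factor Hardness of Vertex Expansion in Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of approximating the size of the smallest neighbor set of a $k$-subset of $[N]$ in a bipartite graph on $([N],[M])$. The problem is known as Small Set Bipartite Vertex Expansion or Min $k$-Union. To our knowledge, polynomial-factor hardness was known only under average-case assumptions. We derive it from the worst-case hardness of 3SAT. There is an absolute constant $\epsilon>0$ such that, unless 3SAT with $n$ clauses has a randomized $2^{n^{0.51}}$-time algorithm:
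\begin{enumerate}
\item No polynomial time algorithm approximates the problem within $N^{\epsilon}$, even for left degree $O(\log^3N)$. The same factor holds for Densest $k$-Subhypergraph.
\item No polynomial time algorithm distinguishes a $(\le K,D^{0.99})$-expander of polylogarithmic left degree $D$ from a graph in which some set $S$ of size at most $K$ has at most $N^{-\epsilon}|S|$ neighbors.
\end{enumerate}
The proof combines a gap theorem for matrix equations in the rank metric, a gadget built from linearized polynomials, and the polynomial Freiman--Ruzsa theorem.
\end{abstract}

\section{Introduction}
This paper is about the complexity of measuring vertex expansion. Let $G=([N],[M],E)$ be a bipartite graph with maximum left degree $D$, and write $\Gamma(S)$ for the set of neighbors of $S\subseteq[N]$.

\begin{definition}
$G$ is a $(k,s)$-disperser if $|\Gamma(S)|\ge s$ whenever $|S|=k$. It is a $(\le K,a)$-expander if $|\Gamma(S)|\ge a|S|$ whenever $|S|\le K$.
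\end{definition}

Random graphs are excellent dispersers and expanders, so one would like to check these properties in a given graph. Chen \cite{Chen} asked how well $\min_{|S|=k}|\Gamma(S)|$ can be approximated. He gave Lasserre integrality gaps and a constant-factor hardness result under the Small-Set Expansion hypothesis, and he raised the question of stronger hardness results. The problem is now called Small Set Bipartite Vertex Expansion (SSBVE) or Min $k$-Union. The best known algorithm, by Chlamt\'a\v{c}, Dinitz and Makarychev \cite{CDM}, has ratio $N^{1/4+\delta}$ for any fixed $\delta>0$. Our main result shows that a polynomial ratio is necessary.

\begin{theorem}\label{main}
There is an absolute constant $\epsilon>0$ such that for every $\gamma>0$, a randomized algorithm running in time $2^{O(n^{1/2+\gamma})}$ maps a 3CNF formula with $n$ clauses to integers $k,s$ and a bipartite graph on $([N],[M])$, with $M\le N$ and left degree $O(\log^3N)$, such that:
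\begin{enumerate}
\item If the formula is satisfiable, then with probability $1-o(1)$ some $k$-subset of $[N]$ has at most $s$ neighbors.
\item If it is unsatisfiable, then the graph is always a $(\lceil k/N^{\epsilon}\rceil,N^{\epsilon}s)$-disperser.
\end{enumerate}
\end{theorem}

Both parameters have a gap. So the theorem also applies to Densest $k$-Subhypergraph, where one chooses a given number of right vertices so as to contain as many neighborhoods as possible.

\begin{corollary}\label{cor}
Suppose that for some $\gamma>0$, 3SAT with $n$ clauses has no bounded-error randomized algorithm with running time $2^{O(n^{1/2+\gamma})}$. Then neither SSBVE nor Densest $k$-Subhypergraph has a polynomial time algorithm with ratio $N^{\epsilon/2}$. If 3SAT needs randomized time $2^{n^{1-o(1)}}$, this ratio needs time $N^{(\log N)^{1-o(1)}}$.
\end{corollary}

For expanders, we can make every small set expand in the negative case.

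\begin{theorem}\label{exp}
There is an absolute constant $\epsilon'>0$ such that for every $\delta\in(0,1)$, under the first assumption of Corollary \ref{cor}, no polynomial time algorithm distinguishes the following cases. The input is an integer $K$ and a bipartite graph $G$ with at most $N$ vertices on each side and left degree $D\le(\log N)^{O(1/\delta)}$.
\begin{enumerate}
\item $G$ is a $(\le K,D^{1-\delta})$-expander.
\item Some nonempty set $S$ of at most $K$ left vertices has $|\Gamma(S)|\le N^{-\epsilon'}|S|$.
\end{enumerate}
\end{theorem}

Earlier worst-case lower bounds were subpolynomial. Khot and Saket \cite{KS}, building on Khot's quasi-random PCP \cite{Khot}, ruled out every constant factor for bipartite expansion unless NP has subexponential algorithms. Hair and Sahai \cite{HS} recently adapted these PCPs to superconstant parameters. The largest previous factor is $N^{1/(\log\log N)^{c}}$. It follows from Manurangsi's theorem on Densest $k$-Subgraph \cite{Man}, which assumes the Exponential Time Hypothesis (ETH). Constant-factor NP-hardness for Densest $k$-Subgraph has been reported very recently (see \cite{Ras}). Polynomial factors were known from average-case assumptions: random local one-way functions \cite{App}, and the Hypergraph Dense-vs-Random conjecture, which gives the exponent $1/4$ \cite{CDM}.

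The factors in the worst-case literature are also subpolynomial for Red-Blue Set Cover \cite{DS,DHK}, to which SSBVE reduces with a polylogarithmic loss \cite{CMV}. Dinur \cite{Din} obtained the factor $N^{\alpha}$ for Label Cover under Gap-ETH, but with $\alpha$ shrinking as the exponent of the running time grows.

We do not assume ETH. A refutation of ETH was announced in October 2026, and recent work uses weaker hypotheses \cite{MIT,KM}. Our assumption only asks for time slightly above $2^{\sqrt n}$.

Section 2 fixes notation and outlines the proof. Section 3 reduces 3SAT to matrix equations, and Section 4 creates a gap in the rank metric. Section 5 passes from matrices to subspaces. Section 6 passes from subspaces to bipartite graphs and proves the results above.

\subsection{Discussion}
Our results have several limitations. The reduction is randomized and has size $2^{n^{1/2+\gamma}}$, so it does not prove NP-hardness. The exponent $\epsilon$ is tiny compared with the conjectured $1/4$. The left degree is polylogarithmic, so we obtain nothing for Densest $k$-Subgraph on graphs, and the expanders of Theorem \ref{exp} are not lossless. Each of these is a natural open problem.

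\section{Preliminaries}
Throughout, $F$ is a field of size $q=2^{3j}$ and $g$ generates $F^*$. We use two odd divisors of $q-1$:
\[
C=2^j-1\qquad\text{and}\qquad m=C/\kappa .
\]
Here $\kappa=2^{j_0}-1$ is an absolute constant chosen in Section 5, and $j$ is a large multiple of $j_0$. Thus $q\ge C^3$ and $q=O(m^3)$. The constants of Sections 3 and 4 do not depend on $\kappa$. Dimensions are over $F$ unless we say otherwise.

\begin{definition}
A \emph{matrix system} of size $\nu$ is a list of at most $\nu$ equations in unknown square matrices of a common dimension. Each equation has the form $X=X'X''$, $X=X'+X''$ or $X=B$, where $B$ is a given matrix over $F$. An assignment is a \emph{$\rho$-solution} if the two sides of every equation differ by a matrix of rank at most $\rho$.
\end{definition}

A polynomial identity with $O(1)$ monomials of length $O(1)$ and matrix coefficients can be written as $O(1)$ such equations by naming the intermediate results. Since $\rk(XY-X'Y')\le\rk(X-X')+\rk(Y-Y')$, a $\rho$-solution of these equations satisfies the identity up to rank $O(\rho)$. We use this without comment.

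\begin{definition}
A \emph{subspace system} consists of an $F$-space $Z$, an integer $h$, and linear maps $\phi_1,\dots,\phi_J$ on $Z$ with integer bounds $0\le h_i\le h$. A subspace $W\subseteq Z$ is a \emph{$\rho$-solution} if $\dim W\ge h-\rho$ and $\dim\phi_i(W)\le h_i+\rho$ for all $i$.
\end{definition}

In both cases a \emph{solution} is a $0$-solution.

\subsection{Proof Overview}
A subspace system is a linear version of SSBVE. Suppose $\dim Z=O(m)$, and we cannot tell whether the system has a solution or has no $\Omega(m)$-solution. We form a graph with $q^{O(m)}$ vertices whose edges record sums of vectors and the maps $\phi_i$. By the polynomial Freiman--Ruzsa theorem, a set with few neighbors in this graph is close to a subspace, and the gap becomes $q^{\Omega(m)}$. A subspace carries about $m^2$ symbols of information while a vertex carries about $m$. This is why the graph can be much smaller than $2^n$.

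We first encode 3SAT by a constant number of equations in matrices of dimension $m\approx\sqrt n$. We then amplify a violation of rank one to rank $\Omega(m)$. For this we lift each matrix to a polynomial in two variables with $yx=\omega xy$, and evaluate it on a grid of constant size. An error-locator argument in the style of Berlekamp--Welch and Polishchuk--Spielman \cite{PS} turns an approximate solution into an exact solution in rational functions. These may have poles of small rank. One more equation, which increases the rank of any such pole, excludes them.

The remaining obstacle is the one that separates SSBVE from ordinary constraint satisfaction. We want to represent a matrix $X$ by its graph $\{(a,Xa)\}$. But a subspace system only bounds projections from above, so a cheating subspace may use few inputs $a$, with many outputs for each. In Section 5 we give upper bounds on some projections that force another projection to be almost \emph{injective}. The proof uses the finiteness of $F$. It combines folded Wronskians with linearized polynomials, as in work on list decoding and dimension expanders \cite{GR,GK,GWX,GRX}. Random hashing then makes the honest solutions of this gadget represent any prescribed matrix, much as locally dense codes are used in \cite{DMS}.

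\subsection{Additive Combinatorics}
We use the following consequence of two known theorems.

\begin{theorem}\label{pfr}
There is an absolute constant $c$ with the following property. Let $L\ge2$, and let $A,B,B'$ be subsets of size at most $LQ$ of a finite $\mathbb F_2$-space. Suppose at least $Q^2/L$ pairs in $A\times B$ have their sum in $B'$. Then some coset of an $\mathbb F_2$-subspace $H$ with $|H|\le LQ$ contains at least $Q/L^c$ points of $A$.
\end{theorem}

Indeed, the Balog--Szemer\'edi--Gowers theorem \cite[Theorem 2.29]{TV} and Ruzsa's triangle inequality give $A'\subseteq A$ with $|A'|\ge Q/L^{O(1)}$ and $|A'+A'|\le L^{O(1)}|A'|$. Gowers, Green, Manners and Tao \cite{GGMT} proved that if $|A'+A'|\le K|A'|$, then $A'$ is covered by $2K^{12}$ cosets of a subspace of size at most $|A'|$. The use of this combination for linearity testing goes back to Samorodnitsky \cite{Sam}.

\section{From 3SAT to Matrix Equations}
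\begin{lemma}\label{exact}
There is an absolute constant $\nu_0$ such that the following holds for every $\gamma\in(0,1)$, all large $n$, and $m\ge n^{1/2+\gamma}$. In time $\mathrm{poly}(q)$ we can map a 3CNF formula with $n$ clauses to a matrix system of size $\nu_0$ and dimension $m$. If the formula is satisfiable, the system has a solution over $F$. If the system has a solution over any extension field of $F$, the formula is satisfiable.
\end{lemma}

\begin{proof}
We first build a system of size $O_\gamma(\log^2n)$ and then pack it.

\emph{Coordinatewise products.} We place independent products inside one matrix product, as in \cite{CW}. By Behrend's theorem \cite{Beh}, there are a constant $c$ and a set $\mathcal S\subseteq\{0,\dots,c-1\}$ without nontrivial three-term progressions such that $b:=c|\mathcal S|\ge(3c)^{2-\gamma}$. Index $F^b$ by pairs $(i,\delta)$ with $0\le i<c$ and $\delta\in\mathcal S$. Let $\mu_1(z)\in\Mat_{3c}$ have $z_{i,\delta}$ in position $(i,i+\delta)$, and let $\mu_2(z)$ have it in position $(i+\delta,i+2\delta)$, with zeros elsewhere. Let $\mu_3$ read off the positions $(i,i+2\delta)$. Then $\mu_3(\mu_1(z)\mu_2(z'))$ is the coordinatewise product $z\odot z'$.

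Let $\ell$ be least with $b^\ell\ge3n$. Identify $F^b$ with a coordinate subspace of $\Mat_{3c}$, so that $F^{[b]^\ell}\subseteq\Mat_{3c}^{\otimes\ell}=\Mat_{(3c)^\ell}$. A linear map that acts on one tensor factor is a sum of $(3c)^4$ maps $X\mapsto BXB'$, so it costs $O_\gamma(1)$ equations. Hence $O_\gamma(\ell)$ equations express membership in $F^{[b]^\ell}$. The same number express the product
\[
z\odot z'=\mu_3^{\otimes\ell}\big(\mu_1^{\otimes\ell}(z)\,\mu_2^{\otimes\ell}(z')\big).
\]

\emph{Permutations.} Every permutation of $[b]^\ell$ is a product of $2\ell-1$ permutations that each change only one digit, and these can be found in polynomial time \cite{Ben}. Each of them acts as $z\mapsto\sum_{i<b}u_i\odot\tau^iz$, where the $u_i$ are $0/1$ vectors and $\tau$ shifts that digit cyclically. So any permutation of the coordinates costs $O_\gamma(\ell^2)$ equations.

\emph{The formula.} Assign a coordinate to each of the $3n$ occurrences of literals. Let $\tau_1$ cycle through the occurrences of each variable, and let $\tau_2$ cycle through those in each clause. Both fix the unused coordinates. Let $u$ be $1$ at positive literals and $0$ elsewhere. We impose
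\[
z=\tau_1z,\qquad (z-u)\odot\tau_2(z-u)\odot\tau_2^2(z-u)=0 .
\]
A satisfying assignment gives a solution. From a solution over any field, we get a satisfying assignment by making a variable true exactly when its value is $1$.

\emph{Packing.} We now have $\ell'=O_\gamma(\log^2n)$ equations and at most $\ell'$ unknowns $Y_i$, after repeating equations if necessary. Write equation $e$ as
\[
Y_{i_1(e)}=\lambda_eY_{i_2(e)}Y_{i_3(e)}+\lambda'_e(Y_{i_2(e)}+Y_{i_3(e)})+B_e,\qquad\lambda_e,\lambda'_e\in\{0,1\}.
\]
Use four unknown $\ell'\times\ell'$ block matrices $Y,Y^{(1)},Y^{(2)},Y^{(3)}$. Force each $Y^{(r)}$ to be block diagonal by making it commute with a matrix that has distinct scalars on the diagonal blocks. Impose $Y^{(r)}\Pi_r=\Pi_rY$, where $\Pi_r$ has identity blocks at the positions $(e,i_r(e))$ and zeros elsewhere. This makes block $e$ of $Y^{(r)}$ equal to diagonal block $i_r(e)$ of $Y$, and it can be satisfied whenever $Y$ is block diagonal. All $\ell'$ equations are now one identity in $Y^{(1)},Y^{(2)},Y^{(3)}$ with block diagonal coefficients.

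The dimension is $\ell'(3c)^\ell=O_\gamma(n^{1/(2-\gamma)}\log^2n)\le m$. To make it exactly $m$, pad the constants with zeros and add $X=PXP$ for each unknown $X$, where $P$ projects onto the original coordinates.
\end{proof}

\section{A Gap in the Rank Metric}
\begin{theorem}\label{gap}
There are absolute constants $\nu_1$ and $\epsilon_0>0$ such that, for large $m$, we can map in time $\mathrm{poly}(q)$ a matrix system of size $\nu_0$ and dimension $m$ to one of size $\nu_1$ and dimension $m$ with these properties.
\begin{enumerate}
\item If the first system has a solution over $F$, so does the second.
\item If the second has an $\epsilon_0m$-solution over $F$, then the first has a solution over the field $F(\alpha)$ of rational functions.
\end{enumerate}
\end{theorem}

\subsection{A map that increases small ranks}
The next lemma follows the tensor-then-condense method of Forbes and Guruswami \cite{FG}, with the folded Wronskian of Guruswami and Kopparty \cite{GK}.

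\begin{lemma}\label{expand}
For every fixed $r$ and large $m$ there is an explicit map $\mathcal L(\Lambda_1,\dots,\Lambda_r)=\sum_jB_j\Lambda_{i_j}B'_j$ with $O_r(1)$ terms and $B_j,B'_j\in\Mat_m(F)$ such that, over every extension of $F$,
\[
\rk\mathcal L(\Lambda)>\sum_i\rk\Lambda_i\qquad\text{whenever}\qquad0<\sum_i\rk\Lambda_i\le\frac m{100r}.
\]
\end{lemma}

\begin{proof}
Let $c=\lfloor m/20r\rfloor$. View vectors of length $2rm$ as polynomials of degree less than $2rm$. For $0\le i<400r^2$ put $\Phi_i(f)=(f(g^{ic+l}))_{0\le l<c}$.

Let $U$ be a space of such polynomials with dimension $u\le c/2$, and take a basis $f_1,\dots,f_u$ with distinct degrees. The polynomial $\det(f_j(g^lz))_{1\le j,l\le u}$ has degree less than $2rmu$. It is nonzero, because its leading coefficient is a nonzero multiple of a Vandermonde determinant. It vanishes to order at least $\dim(U\cap\ker\Phi_i)$ at each point $g^{ic+l-1}$ with $0\le l\le c-u$, and all these points are distinct. Therefore
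\[
\sum_i\dim(U\cap\ker\Phi_i)\le4rmu/c\le82r^2u .
\]
Let $\bar\Lambda$ be block diagonal with two copies of each $\Lambda_i$, so that its rank is $u=2\sum_i\rk\Lambda_i\le c/2$. Applying the bound to its column space and its row space, we find that some $\Phi_i\bar\Lambda\Phi_i^{T}$ has rank at least $u-\frac{164}{400}u>u/2$. Define $\mathcal L(\Lambda)$ by arranging these $(20r)^2$ matrices of size $c\times c$ as disjoint blocks of an $m\times m$ matrix.
\end{proof}

\subsection{A low-degree test}
In this section $\omega\in F$ has order $m$. On $F^m$, with indices modulo $m$, let $\mathsf Se_l=e_{l+1}$ and $\mathsf De_l=\omega^le_l$. For indeterminates $\alpha,\beta$ put $x=\alpha\mathsf S$ and $y=\beta\mathsf D$, so that $yx=\omega xy$. Let $A$ be the $F$-span of the matrices $x^iy^j$ with $i,j\in\mathbb Z$, and let $A_d$ be the span of those with $|i|,|j|\le d$. The lexicographically leading coefficient of a nonzero element of $A$ is an invertible matrix. Hence \emph{every nonzero element of $A$ is invertible over $F(\alpha,\beta)$}.

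Fix $\Omega\subset F^*$ consisting of $101$ elements with distinct $m$-th powers. An \emph{array} is a family $X=(X_{a,b})_{a,b\in\Omega}$ of matrices in $\Mat_m(F)$. Evaluation at $(\alpha,\beta)=(a,b)$ gives a ring homomorphism $\ev$ from $A$ to arrays. The matrices $\mathsf S^i\mathsf D^j$ with $0\le i,j<m$ form a basis of $\Mat_m(F)$, and $x^m=\alpha^m$, $y^m=\beta^m$ are scalars. So by interpolation, $\ev$ is a bijection from $A_{(101m-1)/2}$ onto the arrays. The \emph{$x$-degree} and \emph{$y$-degree} of an array are the largest $|i|$ and $|j|$ in its preimage. Reducing the exponents of one variable into this range does not affect those of the other.

Let $G_a=\mathrm{diag}(a^{-l})_{0\le l<m}$. The matrix $G_a(a\mathsf S)G_a^{-1}$ sends $e_l$ to $e_{l+1}$ for $l<m-1$, and sends $e_{m-1}$ to $a^me_0$. Also $G_a$ commutes with $\mathsf D$. We say that $X$ passes the \emph{row test} if, for each $b$, every entry of $G_aX_{a,b}G_a^{-1}$ is a Laurent polynomial in $a^m$ with exponents in $[-2,2]$. This amounts to $O(1)$ linear matrix identities, which express each $G_aX_{a,b}G_a^{-1}$ through those for five fixed values of $a$.

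Every array in $\ev(A_{2m})$ passes the row test. Conversely, an array that passes has $x$-degree at most $3m$. To see this, consider the array supported on one value of $b$ for which $G_aX_{a,b}G_a^{-1}$ is $a^{hm}$ times the matrix unit $(l',l)$. It equals $\ev(x^{hm+l'-l}\delta(y))$, where the polynomial $\delta$ is the indicator of $b\omega^l$ on the set $\Omega\langle\omega\rangle$.

In the basis $e'_l=\sum_i\omega^{il}e_i$, the matrix $\mathsf D$ is the cyclic shift and $\mathsf S$ is diagonal. Exchanging the two variables in this basis defines the \emph{column test}. Arrays in $\ev(A_{2m})$ pass it, and arrays that pass it have $y$-degree at most $3m$.

\begin{definition}
Let $T=(T_{a,b})$ be a family of subspaces of $F^m$. An element $E\in A$ \emph{kills} $T$ if $E(a,b)T_{a,b}=0$ for all $a,b\in\Omega$. An array $X$ \emph{represents} $R\in\Mat_m(F(\alpha,\beta))$ with degree $d$ and error $T$ if, for every $d'\le13m-d$ and every $E\in A_{d'}$ that kills $T$,
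\[
ER\in A_{d'+d}\qquad\text{and}\qquad\ev(ER)=\ev(E)X .
\]
\end{definition}

For $B\in A_d$, the array $\ev(B)$ represents $B$ with degree $d$ and error $0$. Suppose $X,X'$ represent $R,R'$ with degrees $d,d'$ and errors $T,T'$. Then $X+X'$ represents $R+R'$ with degree $\max(d,d')$ and error $T+T'$. Also $XX'$ represents $RR'$ with degree $d+d'$ and error $T+XT'$, because if $E$ kills $T+XT'$ then $ER$ kills $T'$.

If all $\dim T_{a,b}=O(\rho)$, then killing $T$ imposes $O(\rho m)$ linear conditions. So some nonzero element of $A_{O(\sqrt{\rho m})}$ kills $T$.

\begin{lemma}\label{decode}
Suppose $X$ satisfies each identity of the two tests up to rank $O(\rho)$, where $\rho/m$ is a small enough constant. Then $X$ represents some $R$ with degree $3m$ and an error $T$ with all $\dim T_{a,b}=O(\rho)$.
\end{lemma}

\begin{proof}
Interpolation from the five fixed values gives arrays $X^{\rm row}$ and $X^{\rm col}$ that pass the respective tests and differ from $X$ by rank $O(\rho)$ at each point. Let $T_{a,b}$ be the sum of the column spaces of the two differences. If $E\in A_{d'}$ kills $T$ and $d'\le10m$, then $\ev(E)X=\ev(E)X^{\rm row}=\ev(E)X^{\rm col}$. So both degrees of this array are at most $d'+3m$, and it equals $\ev(P_E)$ for some $P_E\in A_{d'+3m}$.

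Fix a nonzero $E_0\in A_m$ that kills $T$, and put $R=E_0^{-1}P_{E_0}$. Let $E$ be as above. Since $2\dim A_{30m}>\dim A_{40m}$, there are $H,H_0\in A_{30m}$, not both zero, with $HE=H_0E_0$. Here $H\ne0$, because $E_0$ is invertible. The element $HP_E-H_0P_{E_0}\in A_{43m}$ evaluates to zero, so it is zero. Hence $P_E=H^{-1}H_0E_0R=ER$.
\end{proof}

\subsection{Proof of Theorem \ref{gap}}
If $R\in\Mat_m(F(\alpha,\beta))$ has no pole along $\beta=1$, put $R^\circ=G_\alpha R(\alpha,1)G_\alpha^{-1}$. This is a ring homomorphism into $\Mat_m(F(\alpha))$. Every $B\in\Mat_m(F)$ has a lift $\tilde B\in A_m$ with $\tilde B^\circ=B$. Indeed, the matrix unit $(l',l)$ lifts to $x^{l'-l}\delta(y)$, where $\delta$ is the indicator of $\omega^l$ on $\langle\omega\rangle$. Also, if $P\in A_{2m}$ and $P^\circ=0$, then $P\in(y^m-1)A_{2m}$. This holds because, writing $P=\sum_ix^if_i(y)$, every $f_i$ vanishes on $\langle\omega\rangle$.

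\paragraph{Construction.} We first write equations for unknowns in $A$. Take one unknown for each unknown of the given system. For each given equation $e$, let $\tilde e$ be the difference of its two sides with the constants lifted. Add an unknown $R'_e$ and the equation
\begin{equation}\label{lift}
\tilde e=(y^m-1)R'_e .
\end{equation}
Add nine more unknowns $R''_{ij}$, for $i,j\in\{-1,0,1\}$. Let $R_1,\dots,R_r$ list \emph{all} the unknowns, so that $r=O(1)$. Let $\tilde{\mathcal L}$ be the map of Lemma \ref{expand} with its constants lifted. The last equation is
\begin{equation}\label{kill}
\sum_{i,j}x^{(4m+1)i}R''_{ij}\,y^{(4m+1)j}=\lambda\,\tilde{\mathcal L}(R_1,\dots,R_r).
\end{equation}
The left side is a linear bijection from $A_{2m}^9$ to $A_{6m+1}$, and $\tilde{\mathcal L}$ maps $A_{2m}^r$ into $A_{4m}$. So for all but $O(m^2)$ values of $\lambda\in F$, equation \eqref{kill} is a nonsingular square linear system in $R''\in A_{2m}^9$. We fix a nonzero such $\lambda$.

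The new matrix system has an unknown array $X_i$ for each $R_i$. It imposes the row and column tests on each array, and imposes \eqref{lift} and \eqref{kill} at every point of $\Omega^2$. Its size is $O(1)$.

\paragraph{Completeness.} Lift a solution to $A_m$. Then $\tilde e\in A_{2m}$ and $\tilde e^\circ=0$, so \eqref{lift} has a solution $R'_e\in A_{2m}$. Solve \eqref{kill} for $R''$, and evaluate all the unknowns on $\Omega^2$.

\paragraph{Soundness.} Take a $\rho$-solution with $\rho=\epsilon_0m$. By Lemma \ref{decode}, each $X_i$ represents some $R_i$. Let $\Psi$ be the difference of the two sides of \eqref{lift} or \eqref{kill}. Then $\Psi(X)$ represents $\Psi(R)$ with degree $12m$ and an error of dimension $O(\rho)$. Also $\Psi(X)$ has rank $O(\rho)$ at each point. Choose a nonzero $E\in A_m$ that kills both this error and the column spaces of $\Psi(X)$. Then $E\Psi(R)\in A_{13m}$ evaluates to zero, so $\Psi(R)=0$. Thus the $R_i$ satisfy \eqref{lift} and \eqref{kill} exactly.

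Suppose that some $R_i$ has a pole along $\beta=1$, and let $h\ge1$ be the largest order of such a pole. Put $\Lambda_i=((\beta-1)^hR_i)^\circ$. These matrices are not all zero. For each $i$ there is a nonzero $E\in A_\eta$ with $\eta=O(\sqrt{\epsilon_0}\,m)$ and $ER_i\in A$, and therefore $E^\circ\Lambda_i=0$. The coefficient of the highest power of $\alpha$ in $E$ is $\mathsf S^{l}f(y)$, for some $l$ and some nonzero Laurent polynomial $f$ with at most $2\eta$ roots in $F^*$. Hence $\rk E^\circ\ge\rk f(\mathsf D)\ge m-2\eta$, and so $\rk\Lambda_i\le2\eta$.

Multiply \eqref{kill} by $(\beta-1)^h$ and apply $\circ$. The left side has rank at most $\sum_i\rk\Lambda_i$. The right side is $\lambda\mathcal L(\Lambda)$. For small enough $\epsilon_0$ this contradicts Lemma \ref{expand}. So no $R_i$ has a pole along $\beta=1$. Applying $\circ$ to \eqref{lift} now gives a solution of the given system over $F(\alpha)$. \qed

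\section{From Matrices to Subspaces}
\begin{theorem}\label{sub}
In randomized time $\mathrm{poly}(q)$ we can map a matrix system of size $\nu_1$ and dimension $m$ to a subspace system with $\dim Z=\Theta(m)$ and $J=O(q)$, and an integer $\rho=\Theta(m)$ with $\rho\le h$, such that:
\begin{enumerate}
\item If the matrix system has a solution, then with probability $1-O(1/q)$ the subspace system has a solution of dimension $h$.
\item If the subspace system has a $\rho$-solution, then the matrix system has an $\epsilon_0m$-solution.
\end{enumerate}
\end{theorem}

Recall that $C=\kappa m$. Put
\[
d=\lceil200m/\kappa\rceil,\qquad s=\lfloor C/50d\rfloor .
\]
We choose the constant $\kappa$ so large that $55d\le\epsilon_0m$, $C\ge200d$, and $C-d>2m$. Then $(s-1)d^2\ge dC/100\ge2m^2$.

\subsection{Forcing a projection to be injective}
In this section $\omega=g^{(q-1)/C}$, which has order $C$. Let $\theta$ be a root of $p(z)=z^C-g$. Then $\theta^q=\omega\theta$. So $p$ is irreducible, the field $\KK=F(\theta)$ has degree $C$ over $F$, and $f(\omega\theta)=f(\theta)^q$ for all $f\in F[z]$. A nonzero polynomial $\sum_{i<e}a_i\xi^{q^i}$ has fewer than $q^e$ roots. This gives the following fact.
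\begin{quote}
$(*)$ If $a_0,\dots,a_{e-1}\in F[z]$ are not all divisible by $p$, then the values $f(\theta)$ of the polynomials $f\in F[z]$ with $\sum_{i<e}a_i(\theta)f(\omega^i\theta)=0$ lie in an $F$-subspace of $\KK$ of dimension less than $e$.
\end{quote}
Let $\mathcal P$ be the space of tuples $w=(w_0,\dots,w_{s-1})$ of polynomials over $F$ of degree less than $C$. Define
\[
\pi(w)=\sum_{j<s}z^{25dj}w_j,\qquad\bar\pi(w)=\pi(w)(\theta),\qquad\win_b(w)=\big(w_j(\omega^ib)\big)_{0\le j<s,\ 0\le i<10d}\quad(b\in F^*).
\]

\begin{lemma}\label{gadget}
Let $W\subseteq\mathcal P$ be a subspace with $\dim W\ge C-2d$ and $\dim\win_b(W)\le12d$ for all $b\in F^*$. Then $\dim(W\cap\ker\bar\pi)\le12d$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the space of $F$-linear maps $W\to F(z)$. It has dimension $\dim W$ over $F(z)$, and spans and dimensions inside $\mathcal N$ are taken over $F(z)$. The substitution $z\mapsto\omega z$ acts on $\mathcal N$ as a semilinear bijection $\sigma$. We regard the coordinates $w_j$ and the map $\pi$ as elements of $\mathcal N$.

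Let $\mathcal N_i$ be the span of all $\sigma^lw_j$ with $0\le l<i$. We have $\mathcal N_C=\mathcal N$, because $\sum_{l<C}\omega^{-lh}\sigma^lw_j$ is $z^h$ times the coefficient of $z^h$ in $w_j$. (The odd number $C$ equals $1$ in $F$.) Also
\begin{equation}\label{window}
\dim\mathcal N_{10d}\le12d .
\end{equation}
Otherwise, the matrix that lists the values $w_j(\omega^iz)$, $i<10d$, on a basis of $W$ has a nonzero minor of order $12d+1$. Its degree is less than $C^2<q-1$, so it is nonzero at some $b\in F^*$. This contradicts the bound on $\win_b(W)$.

For $\ell\in\mathcal N$, let $\langle\ell\rangle$ be the span of all $\sigma^i\ell$, and let $o(\ell)$ be its dimension. The first $o(\ell)$ of the maps $\ell,\sigma\ell,\dots$ form a basis of $\langle\ell\rangle$. They all vanish on $\ker\ell$, so $o(\ell)\le\dim_F\ell(W)$. Call $\ell$ \emph{small} if $o(\ell)<10d$, and \emph{large} if $o(\ell)\ge\dim W-2d$. A large element has $o(\ell)\ge C-4d$.

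\emph{Step 1: every $\ell\in\mathcal N_1$ is small or large.} If $\ell$ is not small, then $\langle\ell\rangle\cap\mathcal N_{10d}$ has dimension at least $10d$. By \eqref{window}, the image of $\mathcal N_{10d}$ in $\mathcal N/\langle\ell\rangle$ has dimension at most $2d$. The images of $\mathcal N_1,\mathcal N_2,\dots$ increase strictly until they stabilize, since $\mathcal N_{i+1}=\mathcal N_1+\sigma\mathcal N_i$. So they have stabilized by step $10d$, and $\dim\mathcal N/\langle\ell\rangle\le2d$.

An $F(z)$-linear combination $\ell$ of two small elements of $\mathcal N_1$ has $o(\ell)<20d<C-4d$, so it is small. Moreover, some coordinate $w_*$ is large. Otherwise $\mathcal N=\mathcal N_{10d}$, contradicting \eqref{window}.

\emph{Step 2: $\pi$ is large.} Suppose it is small. Then $\sum_{i<10d}a_i\sigma^i\pi=0$ for some polynomials $a_i$, not all divisible by $p$. By $(*)$, $\dim_F\bar\pi(W)<10d$. On $W\cap\ker\bar\pi$, the polynomial $\pi(w)/p$ satisfies the same relation, because $p(\omega z)=p(z)$. It has degree less than $C$, so it is determined by its value at $\theta$. By $(*)$ again, we conclude that $\dim_F\pi(W)<20d$.

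For $1\le j\le s$ let $\pi_j=\sum_{i<j}z^{25di}w_i$. Its values have degree less than $C+25d(j-1)$, and on $\ker\pi$ they are divisible by $z^{25dj}$. Hence
\[
o(\pi_j)\le\dim_F\pi_j(W)\le(C-25d)+20d<C-4d .
\]
So every $\pi_j$ is small, and then so is every coordinate. This contradicts the existence of $w_*$.

\emph{Step 3.} By \eqref{window} there is a relation
\[
\sum_{i<10d}a_i\sigma^i\pi=\sum_{i<10d}b_i\sigma^iw_*
\]
with polynomial coefficients, not all divisible by $p$. Suppose every $b_i$ is divisible by $p$. Then $\dim_F\bar\pi(W)<10d$ by $(*)$. The multiples of $p$ of degree less than $C+25ds$ form a space of dimension $25ds\le C/2$. So $o(\pi)\le10d+C/2<C-4d$, contradicting Step 2.

Thus some $b_i$ is not divisible by $p$. For $w\in W\cap\ker\bar\pi$, the left side of the relation vanishes at $\theta$, because $\pi(w)(\omega^i\theta)=\bar\pi(w)^{q^i}=0$. By $(*)$, $w_*(\theta)$ lies in a fixed space of dimension less than $10d$, and this value determines $w_*$. Finally, the kernel of $w_*$ on $W$ has dimension at most $\dim W-o(w_*)\le2d$.
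\end{proof}

\subsection{The honest subspaces represent every matrix}
For $\mathbf c=(c_{jil})$ with entries in $F$, where $1\le j<s$ and $0\le i,l<d$, let $W_{\mathbf c}\subseteq\mathcal P$ consist of the tuples
\[
w_0=f,\qquad w_j=\sum_{i,l<d}c_{jil}\,z^lf(\omega^iz)\quad(j\ge1),\qquad\deg f<C-d .
\]
Then $\dim W_{\mathbf c}=C-d$. The vector $\win_b(w)$ depends only on the values $f(\omega^ib)$ with $i<11d$, so $\dim\win_b(W_{\mathbf c})\le11d$. Moreover $\bar\pi(w)=E_{\mathbf c}(w_0(\theta))$, where $E_{\mathbf c}$ is the $F$-linear map on $\KK$ given by
\[
E_{\mathbf c}(\xi)=\xi+\sum_{j,i,l}c_{jil}\,\theta^{25dj+l}\xi^{q^i}.
\]

\begin{lemma}\label{cover}
Choose $F$-linear maps $\iota:F^m\to\KK$, $\Pi:\KK\to F^m$ and $Y:F^m\to F^m$ uniformly and independently. For every fixed $X\in\Mat_m(F)$, with probability at least $1-3/q$ there is a $\mathbf c$ such that $E_{\mathbf c}$ is invertible and $X=\Pi E_{\mathbf c}^{-1}\iota+Y$.
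\end{lemma}

\begin{proof}
If all entries of $\mathbf c$ except $c_{100}$ are fixed, at most $C$ values of $c_{100}$ make $E_{\mathbf c}$ singular. So at least $\frac12q^{(s-1)d^2}\ge q^{m^2+1}$ choices are invertible. The exponents $25dj+l$ are distinct and less than $C$. So for $\mathbf c\ne\mathbf c'$, the difference $E_{\mathbf c'}-E_{\mathbf c}$ is a nonzero polynomial of degree at most $q^{d-1}$, and it has rank at least $C-d>2m$. For invertible choices, $\Delta=E_{\mathbf c}^{-1}-E_{\mathbf c'}^{-1}$ has the same rank.

At most $q^{2mi}$ tuples of $m$ vectors in $F^m$ have rank $i$. Such a tuple lies in $\ker\Delta\iota$ with probability $q^{-i\rk\Delta}$. Hence
\[
\Pr[\Pi\Delta\iota=0]=q^{-m^2}\,\mathbb E\,|\ker\Delta\iota|^m\le q^{-m^2}\sum_{i\ge0}q^{2mi-i\rk\Delta}\le(1+2/q)\,q^{-m^2}.
\]
Let $n_X$ count the suitable $\mathbf c$. Since $Y$ is uniform, each invertible choice is suitable with probability $q^{-m^2}$, and each pair with probability at most $(1+2/q)q^{-2m^2}$. So $\mathbb En_X\ge q$ and $\mathrm{Var}(n_X)\le(3/q)(\mathbb En_X)^2$. Chebyshev's inequality finishes the proof.
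\end{proof}

\subsection{Proof of Theorem \ref{sub}}
Sample $\iota,\Pi,Y$ as in Lemma \ref{cover}. We describe a constant number of unknown subspaces, with prescribed dimensions and constraints between them. For each unknown matrix $X$ there are three:
\begin{enumerate}
\item $W_X\subseteq\mathcal P$ has dimension $C-d$, and $\dim\win_b(W_X)\le11d$ for all $b\in F^*$.
\item $V_X\subseteq F^m\times F^m$ has dimension $m$.
\item $U_X\subseteq\{(a,w)\in F^m\times\mathcal P:\bar\pi(w)=\iota a\}$ has dimension $m-d$. For $(a,w)\in U_X$ we require $w\in W_X$ and $(a,\Pi(w_0(\theta))+Ya)\in V_X$.
\end{enumerate}
For each equation $e$ there is a subspace $T_e$ of dimension $m$:
\begin{itemize}
\item For $X=X'X''$, it consists of triples $(a,b,c)\in(F^m)^3$, and we require $(a,b)\in V_{X''}$, $(b,c)\in V_{X'}$ and $(a,c)\in V_X$.
\item For $X=X'+X''$, it consists of triples, and we require $(a,b)\in V_{X'}$, $(a,c)\in V_{X''}$ and $(a,b+c)\in V_X$.
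\item For $X=B$, it consists of vectors $a\in F^m$, and we require $(a,Ba)\in V_X$.
\end{itemize}

Denote these unknowns by $W^{(v)}\subseteq Z^{(v)}$, for $v=1,\dots,\nu$, and their prescribed dimensions by $h^{(v)}$. Put $Z=\bigoplus_vZ^{(v)}$ and $h=\sum_vh^{(v)}$. The subspace system has the following maps:
\begin{itemize}
\item each coordinate projection $\mathrm{pr}_v$, with bound $h^{(v)}$;
\item each $\win_b$, applied to each summand $\mathcal P$, with bound $11d$;
\item for each requirement of the form $\phi(W^{(v)})\subseteq W^{(v')}$, the map $\phi\circ\mathrm{pr}_v+\mathrm{pr}_{v'}$, with bound $h^{(v')}$.
\end{itemize}
Let $\rho=\lfloor d/(2\nu+2)\rfloor$.

\paragraph{Completeness.} Fix a solution of the matrix system. With probability $1-O(1/q)$, Lemma \ref{cover} gives a $\mathbf c$ for each of its matrices $X$. Take $W_X=W_{\mathbf c}$, and let $V_X$ be the graph of $X$. For $a$ in a subspace of codimension at most $d$, we have $E_{\mathbf c}^{-1}\iota a=f(\theta)$ with $\deg f<C-d$. The corresponding pairs $(a,w)$ supply $U_X$. Each $T_e$ is obtained by letting $a$ range over $F^m$. The direct sum of all these subspaces is a solution.

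\paragraph{Soundness.} Let $W$ be a $\rho$-solution, and put $W^{(v)}=\mathrm{pr}_v(W)$. Then $h^{(v)}-\nu\rho\le\dim W^{(v)}\le h^{(v)}+\rho$, and $W$ has codimension at most $(\nu+1)\rho$ in $\bigoplus_vW^{(v)}$. For each requirement we get $\dim(\phi(W^{(v)})+W^{(v')})\le h^{(v')}+(\nu+2)\rho$. So the requirement holds on a subspace of $W^{(v)}$ of codimension at most $(2\nu+2)\rho\le d$. All dimension conditions also hold up to an additive $d$.

Thus Lemma \ref{gadget} applies to $W_X$. Both requirements on $U_X$ hold on a subspace of dimension at least $m-4d$. The elements of this subspace with $a=0$ have $w\in W_X\cap\ker\bar\pi$, so they span at most $12d$ dimensions. Hence the projection of $V_X$ to its first coordinate has dimension at least $m-16d$. Since $\dim V_X\le m+d$, we can choose a matrix, which we again call $X$, whose graph contains a subspace of codimension at most $17d$ in $V_X$.

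For each equation $e$, all the pairs in its requirements lie in these graphs on a subspace of $T_e$ of dimension at least $m-d-3\cdot18d=m-55d$. On this subspace, $a$ determines the other coordinates, and the two sides of $e$ agree on $a$. So the chosen matrices form a $55d$-solution, and $55d\le\epsilon_0m$. \qed

\section{Hardness for Dispersers and Bipartite Expanders}
Given a subspace system, put $Q=q^h$ and define a bipartite graph as follows. The left vertices are the triples $(w,w',\xi)\in Z\times Z\times F^h$. The right side is the disjoint union of $Z$, $F^h$, and the sets $\phi_i(Z)\times F^{h-h_i}$. The triple $(w,w',\xi)$ is adjacent to:
\begin{enumerate}
\item $w'$ and all the vectors $w+\lambda w'$ with $\lambda\in F$, in $Z$;
\item $\xi$, in $F^h$;
\item $(\phi_i(w),\xi_1,\dots,\xi_{h-h_i})$, for each $i$.
\end{enumerate}
If $W$ is a solution of dimension $h$, then $W\times W\times F^h$ has $Q^3$ elements and at most $(J+2)Q$ neighbors.

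\begin{lemma}\label{sets}
There is an absolute constant $c_1\ge1$ such that the following holds for all $L\ge2$. If some set $S$ has $|S|\ge Q^3/L$ and $|\Gamma(S)|\le LQ$, then the subspace system has a $(c_1\log_qL)$-solution.
\end{lemma}

Theorem \ref{pfr} only produces $\mathbb F_2$-subspaces, so we first show how to recover $F$-linearity. For $\mathbb F_2$-subspaces let $\dist(U,U')=\dim_{\mathbb F_2}(U+U')-\dim_{\mathbb F_2}(U\cap U')$. Results of the following kind on almost invariant subspaces appear in \cite{KP}.

\begin{lemma}\label{median}
If an $\mathbb F_2$-subspace $H\subseteq Z$ has $\dist(H,\lambda H)\le\delta$ for all $\lambda\in F^*$, then $\dist(W,H)\le\delta$ for some $F$-subspace $W$.
\end{lemma}

\begin{proof}
With dimensions over $\mathbb F_2$, we have $\dist(U,U')=2\dim(U+U')-\dim U-\dim U'$, which is submodular in $U$. So $\Phi(U)=\mathbb E_{\lambda\in F^*}\dist(U,\lambda H)$ is submodular, and a sum of minimizers of $\Phi$ is a minimizer. Since $\Phi$ is invariant under $F^*$, its largest minimizer $W$ is an $F$-subspace. Then $\dist(W,H)=\Phi(W)\le\Phi(H)\le\delta$.
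\end{proof}

\begin{proof}[Proof of Lemma \ref{sets}]
Let $\mathcal A=\Gamma(S)\cap Z$. Call $w$ and $w'$ \emph{partners} if $(w,w',\xi)\in S$ for some $\xi$. In that case $\mathcal A$ contains $w'$ and every $w+\lambda w'$.

Let $\mathcal A_1\subseteq\mathcal A$ consist of the vectors that are the first coordinate of at least $Q^2/2L^2$ triples of $S$. These vectors account for at least $Q^3/2L$ triples. Each $w\in\mathcal A_1$ has at least $Q/2L^2$ partners. It also occurs with at least $Q/2L^3$ values of $\xi$, and hence with at least $q^{h-h_i}/2L^3$ prefixes of length $h-h_i$. Counting the neighbors of the third kind gives
\begin{equation}\label{image}
|\phi_i(\mathcal A_1)|\le2L^4q^{h_i}\qquad\text{for all }i.
\end{equation}

At least $Q^2/2L$ pairs in $\mathcal A_1\times\mathcal A$ have their sum in $\mathcal A$. By Theorem \ref{pfr}, there is an $\mathbb F_2$-subspace $H$ with $|H|\le2LQ$ and a coset $u+H$ such that $\mathcal A_2=\mathcal A_1\cap(u+H)$ has at least $Q/L^{O(1)}$ elements. By averaging, there is a set $\mathcal B$ of at least $Q/L^{O(1)}$ vectors $w'$ that each have at least $Q/L^{O(1)}$ partners $w\in\mathcal A_2$.

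For $w'\in\mathcal B$ and $\lambda\in F$, the coset $u+\lambda w'+H$ contains at least $Q/L^{O(1)}$ points of $\mathcal A$. Only $L^{O(1)}$ cosets can do so. Thus, for each $\lambda\ne0$, both $w'+H$ and $\lambda w'+H$ are constant on some subset of $\mathcal B$ of size $Q/L^{O(1)}$. The differences of its elements lie in $H\cap\lambda^{-1}H$. Hence $\dist(H,\lambda H)=O(\log L)$ for all $\lambda\in F^*$.

Lemma \ref{median} gives an $F$-subspace $W$ with $\dist(W,H)=O(\log L)$. So $|W|\le QL^{O(1)}$, and some coset of $W$ contains at least $Q/L^{O(1)}$ points of $\mathcal A_2$. In particular $\dim W\ge h-O(\log_qL)$. The fibers of $\phi_i$ on this coset have size $|W|/|\phi_i(W)|$. Therefore $|\phi_i(W)|\le L^{O(1)}|\phi_i(\mathcal A_2)|$, and \eqref{image} gives $\dim\phi_i(W)\le h_i+O(\log_qL)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\gamma<1$. Choose the least admissible $m\ge n^{1/2+\gamma/2}$, so that $m=O(n^{1/2+\gamma/2})$. Apply Lemma \ref{exact}, Theorem \ref{gap} and Theorem \ref{sub} in turn, and build the graph above. It has $N=|Z|^2Q=q^{\Theta(m)}$ left vertices and $M\le(J+2)|Z|Q\le N$ right vertices. Its left degree is at most $q+J+2=O(m^3)=O(\log^3N)$. The running time is $N^{O(1)}=2^{O(n^{1/2+\gamma})}$.

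Put $k=Q^3$, $s=(J+2)Q$ and $L=q^{\rho/c_1}$. Then $N^{\epsilon_1}\le L\le Q$ for an absolute constant $\epsilon_1>0$. If the formula is satisfiable, then with probability $1-O(1/q)$ some $k$-set has at most $s$ neighbors. If it is unsatisfiable, the subspace system has no $\rho$-solution. By Lemma \ref{sets}, every set of at least $k/L$ left vertices then has more than $LQ$ neighbors. Since $J=O(\log^3N)$, we can take $\epsilon=\epsilon_1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In the two cases of Theorem \ref{main}, the smallest neighbor set of a $k$-set has size at most $s$ or at least $N^\epsilon s$. The number of neighborhoods that fit inside $s$ right vertices is at least $k$ or less than $k/N^\epsilon$. So an algorithm with ratio $N^{\epsilon/2}$ for either problem separates the cases. If it runs in time $N^{(\log N)^{1-\delta}}$, then 3SAT is solved in time $2^{O(n^{(1/2+\gamma)(2-\delta)})}$, where $\gamma>0$ is arbitrary. Both statements follow.
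\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
Start from the graph in the proof of Theorem \ref{main}, and let $D_0$ be its left degree. Keep each left vertex independently with probability $L^{1/3}/Q^2$. Put $K=\lfloor LQ\rfloor$ and $c=\lceil6/\epsilon_1\rceil+3$.

Suppose the formula is unsatisfiable, and let $T$ be a nonempty set of at most $K$ right vertices. Before sampling, $T$ contains the neighborhoods of at most $|T|^3$ left vertices, since $w$, $w'$ and $\xi$ are neighbors of $(w,w',\xi)$. By Lemma \ref{sets}, this number is also less than $Q^3/L$. Use the first bound if $|T|\le Q/L^{1/3}$ and the second otherwise. In both cases the number is at most $Q^2|T|/L^{2/3}$.

So the expected number of these vertices that are kept is at most $|T|/L^{1/3}$. The probability that at least $c|T|$ are kept is at most $L^{-c|T|/3}\le N^{-2|T|}$. By a union bound, with probability $1-o(1)$ this happens for no $T$. Then every set $S$ of at most $K$ kept vertices has $|\Gamma(S)|\ge|S|/c$.

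Now replace each right vertex by $ca$ copies, where $a=\lceil(cD_0)^{1/\delta}\rceil$. The left degree becomes $D\le cD_0a\le a^{1+\delta}$, and each side still has at most $N$ vertices. In the unsatisfiable case the result is a $(\le K,a)$-expander, and $a\ge D^{1-\delta}$. In the satisfiable case, with probability $1-o(1)$, between $L^{1/3}Q/2$ and $K$ vertices of the good set are kept. They have at most $ca(J+2)Q$ neighbors. So we can take $\epsilon'=\epsilon_1/4$.
\end{proof}

\end{document}
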